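\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\e}{\mathbf e}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tp}[1]{{}^t\!#1}
\newcommand{\sing}{\mathfrak S}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\Min}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title[The hyperbolic prime number theorem for $SL_3(\Z)$]
{Unimodular matrices of given norm and the hyperbolic prime number
theorem for $SL_3(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula, valid for almost all $m$ with a power
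saving, for the number of matrices in $SL_3(\Z)$ whose entries have sum of
squares $m$. From it we obtain, unconditionally, the analogue for $SL_3(\Z)$
of the hyperbolic prime number theorem of Friedlander and Iwaniec, in the
asymptotic form conjectured by Nevo and Sarnak.
\end{abstract}

\subjclass[2020]{11N32, 11P55, 11E20}

\maketitle

\section{Introduction}

A basic question about an arithmetic group is how often a given polynomial in
the matrix entries takes a prime value (cf.\ Bourgain, Gamburd and Sarnak
\cite{BGS}). For $SL_n(\Z)$, Nevo and Sarnak \cite[(1.4)]{NS} conjectured an
asymptotic formula, and they proved an upper bound of the predicted order
together with a lower bound for almost primes. Prime points in certain orbits
were found in \cite{NS} and \cite{HN}, and prime values of determinants were
counted in \cite{KW}. The polynomial that arises from the lattice point
problem on the symmetric space is
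\[
\|U\|^2=\tr(\tp UU)=\sum_{i,j}u_{ij}^2 .
\]
Its prime values on $SL_2(\Z)$ are the subject of the hyperbolic prime number
theorem of Friedlander and Iwaniec \cite{FI}, which determines their order of
magnitude under a hypothesis of Elliott--Halberstam type. For recent work on
almost primes in that case, see Sedunova \cite{Se}.

The number of $U\in SL_3(\Z)$ with $\|U\|^2\le X$ is of order $X^3$. An
asymptotic formula for it was given by Duke, Rudnick and Sarnak \cite{DRS}, and
Blomer and Lutsko \cite{BL} reduced the error to $O(X^{5/2+\varepsilon})$ (see
also \cite{CDK}). This is still much larger than the number of solutions of
$\|U\|^2=m$, which should be of order $m^2$. In terms of $\tp UU$, that
equation asks for the positive definite ternary forms of determinant $1$ and
trace $m$. It is thus a cubic equation in only five variables, to which the
circle method does not apply directly.

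Here we settle the problem of prime values for $SL_3(\Z)$, and we allow
arbitrary rational base points. Fix positive definite integral symmetric
matrices $A$ and $B$ of degree $3$, and put
\[
N(U)=\tr(\tp UAUB),\qquad r(m)=\#\{U\in SL_3(\Z)\mid N(U)=m\}.
\]
Let $\sing(m)$ be the product of the local densities of the equation $N(U)=m$.
Our main result is that
\[
\sum_{m\le X}\Bigl|\,r(m)-\frac{6\pi^2}{\zeta(3)\det A\det B}\,
\sing(m)\,m^2\Bigr|\ll X^{3-\delta}
\]
with an absolute constant $\delta>0$ (cf.\ Theorem \ref{main}). A prime number
theorem for $N(U)$ follows (cf.\ Theorem \ref{pnt}). For $A=B=1_3$ it says that
the number of $U\in SL_3(\Z)$ for which $\|U\|^2$ is a prime not exceeding $X$
is asymptotic to
\begin{equation}\label{explicit}
\frac{16\pi^2}{7\zeta(3)}\prod_{p>2}
\Bigl(1-\frac{1+p(\rho(p)-1)}{(p-1)(p^3-1)}\Bigr)\frac{X^3}{\log X},
\end{equation}
where $\rho(p)$ is the number of cube roots of $2$ modulo $p$ (cf.\ Theorem
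\ref{standard}).

For the proof we factor $U$, so that $N(U)$ becomes a bilinear expression
$\tr(SQ)$ in two ternary forms of fixed determinants. This way of preparing a
group for the circle method goes back to Bourgain and Kontorovich \cite{BK}.
Only about $Y^3$ of the $Y^6$ forms of size $Y$ have a given determinant, and
at this density the usual bilinear estimate saves nothing. As in Bourgain
\cite{Bo}, we therefore pass to the differences $Q-Q'$. The forms lie very near
the cone of singular matrices, and the decoupling theorem of Bourgain and
Demeter \cite{BD} shows that their additive energy is essentially minimal
(cf.\ Theorem \ref{energy}). We may then replace $Q-Q'$ by an arbitrary
symmetric matrix at almost no cost. What remains is a mean square over the
coefficients of a linear equation. We treat it by the geometry of numbers
(cf.\ Theorem \ref{bilinear}), in the spirit of the work on random equations
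in \cite{BrD} and \cite{BLS}.

\medskip
\noindent{\bf Notation.}
We write $\Gamma=SL_3(\Z)$ and $\e(x)=\exp(2\pi ix)$. The set of symmetric
matrices of degree $n$ over a ring $\mathcal R$ is $\Sym_n(\mathcal R)$, and
$M[x]=\tp xMx$. For real symmetric matrices, $M\le M'$ means that $M'-M$ is
positive semi-definite. An integral vector or matrix is primitive if its
entries have no common factor. For a real number or vector $x$, we let $|x|$ be
its Euclidean length and $\langle x\rangle$ its distance to the nearest
integral point. The letter $C$ stands for an absolute constant which may change
at each occurrence. Implied constants may depend on $A$, $B$, $\varepsilon$ and
the fixed determinants $D,D_1,D_2$ below. For $X,R\ge1$ we put
\[
\Maj(X,R)=\{\theta\in\R/\Z\mid \langle q\theta\rangle\le R/X
\text{ for some integer } 1\le q\le R\}.
\]
This set has measure at most $2R^2/X$, and $\Min(X,R)$ is its complement.

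\section{The singular series}

Put $d=\det A\det B$. Let $\omega(m,q)$ be the proportion of
$U\in SL_3(\Z/q\Z)$ with $N(U)\equiv m\bmod q$, and let $G(a/q)$ be the mean of
$\e(aN(U)/q)$ over this group. Define
\[
b_q(m)=\sum_{\substack{a\bmod q\\ (a,q)=1}}G(a/q)\,\e(-am/q),\qquad
\sing(m)=\sum_{q=1}^\infty b_q(m).
\]
Then $b_q(m)$ is multiplicative in $q$, and
\begin{equation}\label{density}
\sum_{q'\mid q}b_{q'}(m)=q\,\omega(m,q).
\end{equation}
We shall see that the series converges absolutely, so that
$\sing(m)=\prod_p\lim_k p^k\omega(m,p^k)$. At good primes we pass to symmetric
matrices of fixed determinant and sum over the last column, as Katsurada
\cite[Section 5]{Ka} does for the sums of $\chi(\tr A[U])$.

\begin{prop}\label{local}
Let $q$ be a power of a prime $p\nmid 2d$, and let $p\nmid a$. Let $\chi$ be
the Jacobi symbol modulo $q$, and put $\tau=\sum_{x\bmod q}\e(x^2/q)$. Then
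\[
G(a/q)=\frac{\chi(a)\tau^3}{q^5(1-p^{-3})}
\sum_{t_1t_2t_3\equiv d\bmod q}\chi(t_2)\,\e\bigl(a(t_1+t_2+t_3)/q\bigr).
\]
For $q=p$ we have
\begin{equation}\label{bp}
b_p(m)=\frac1{p^3-1}\sum_{t_1t_2t_3\equiv d\bmod p}
\chi\bigl(t_2(t_1+t_2+t_3-m)\bigr).
\end{equation}
Moreover $|G(a/q)|\le q^{-2}(1-p^{-3})^{-1}$ and
$|b_p(m)|\le 2p^{3/2}/(p^3-1)$.
\end{prop}

\begin{proof}
Unimodular ternary forms over $\Z_p$ are classified by their determinants.
Hence $A=(\det A)\,\tp gg$ with $g\in GL_3(\Z_p)$, and
$Z=(\det A)\,gUB\,\tp U\,\tp g$ is uniformly distributed over the
$q^5(1-p^{-3})$ elements of $\Sym_3(\Z/q\Z)$ of determinant $d$. Since
$N(U)=\tr Z$, we have to sum $\e(a\tr Z/q)$ over these matrices. Write
\[
Z=\begin{pmatrix}M&y\\ \tp y&c\end{pmatrix},\qquad
M=\begin{pmatrix}u&z\\ z&v\end{pmatrix},\qquad \Delta=\det M .
\]
The terms with $p\mid\Delta$ cancel under $c\mapsto c+q/p$. In the others
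$c=M^{-1}[y]+d/\Delta$, and the sum over $y$ is $\tau^2\chi(\Delta)$. Next, the
terms with $p\mid u$ cancel under $v\mapsto v+q/p$. In the others
$v=(\Delta+z^2)/u$, and for fixed $u$ and $\Delta$ the sum over $z$ is
$\tau\chi(au)$. Putting $(t_1,t_2,t_3)=(u,\Delta/u,d/\Delta)$ gives the first
formula. Summation over $a$ gives \eqref{bp}, because $\tau^4=p^2$ when $q=p$.

If we detect $t_1t_2t_3\equiv d$ by Dirichlet characters, the sum in the first
formula becomes an average of products of three Gauss sums. It is therefore at
most $q^{3/2}$ in absolute value. For fixed $t_2$, the sum in \eqref{bp} is, up
to sign, $\sum_{t}\chi(t^3+(t_2-m)t^2+dt/t_2)$, and Hasse's bound $2\sqrt p$
applies.
\end{proof}

\begin{prop}\label{conv}
Uniformly in $m$ and $L\ge1$ we have $\sum_{q>L}|b_q(m)|\ll L^{-1/3}$. In
particular $\sing(m)\ll1$.
\end{prop}

\begin{proof}
It is enough to show that $\sum_q q^{1/3}|b_q(m)|\ll1$. By Proposition
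\ref{local}, the Euler factor of this series at $p\nmid 2d$ is
$1+O(p^{-7/6})$. It remains to prove that $G(a/q)\ll q^{-27/20}$ when $q$ is a
power of a prime $p\mid 2d$ and $p\nmid a$.

Write $B=b\,\mathrm{diag}(\beta_1,\beta_2,\beta_3)\,\tp b$ with $b$ rational
and upper unipotent. Let $U\in SL_3(\Z_p)$ have columns $u_1,u_2,u_3$, and let
$n$ run over the upper unipotent matrices over $\Z_p$. The upper entries
$s,t,w$ of $nb$ arise from those of $n$ by a fixed invertible affine
substitution, and
\[
N(Un)=\beta_1A[u_1]+\beta_2A[u_2+su_1]+\beta_3A[u_3+tu_1+wu_2].
\]
So $N(Un)$ is a quadratic polynomial in the entries of $n$. The determinant of
its Hessian $H$ is a fixed nonzero multiple of
$A[u_1]\,A^{-1}[u_1\times u_2]$. By differencing, the mean of $\e(aN(Un)/q)$
over $n$ has square modulus at most
\[
q^{-3}\#\{h\bmod q\mid Hh\equiv0\}\le\min(1,\,q^{-3}|\det H|_p^{-1}).
\]
Its modulus is thus at most $(q^{-3}|\det H|_p^{-1})^{9/20}$. As $U$ varies,
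each of $u_1$ and $u_1\times u_2$ is uniformly distributed over the primitive
vectors of $\Z_p^3$. A non-degenerate quadratic form $F$ has no singular
primitive zero, so $|F|_p^{-9/10}$ is integrable over these vectors. We
integrate over $U$ and apply Cauchy's inequality to get the required bound.
\end{proof}

\section{Review of lattice point counting and of decoupling}

We recall the two results on which the argument rests. Put
\[
c_0=\frac{2\pi^2}{\zeta(3)\det A\det B}.
\]

\begin{thm}\label{count}
There is an absolute constant $0<\kappa<1/10$ such that, uniformly for
$x\ge1$, $q\ge1$ and $U_0\in\Gamma$,
\[
\#\{U\in\Gamma\mid N(U)\le x,\ U\equiv U_0\bmod q\}
=\frac{c_0x^3}{\#SL_3(\Z/q\Z)}+O(x^{3-\kappa}).
\]
\end{thm}

The case $q=1$ is contained in \cite[Theorem 1]{BL}, since
$N(U)=d^{1/3}\|z^{-1}Uw\|^2$ with suitable $z,w\in SL_3(\R)$. The uniform
equidistribution among residue classes is \cite[Theorem 3.2]{NS}, applied to
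the norm $N(U)^{1/2}$.

The second result is \cite[Theorem 1.1]{BD} for the paraboloid in $\R^3$ and
the exponent $4$.

\begin{thm}\label{dec}
Let $0<\mu<1$, and let $f$ be a Schwartz function on $\R^3$ whose Fourier
transform is supported in
\[
\mathcal N(\mu)=\{(y,c)\in\R^2\times\R\mid |y|<2,\
\bigl|c-|y|^2\bigr|<4\mu\}.
\]
Tile $\R^2$ by a grid of squares $\sigma$ of side $\mu^{1/2}/2$, and let
$f_\sigma$ be the part of $f$ with frequencies in $\sigma\times\R$. Then
$\|f\|_4\ll_\varepsilon\mu^{-\varepsilon}(\sum_\sigma\|f_\sigma\|_4^2)^{1/2}$.
\end{thm}

For a finite set $\Xi\subset\Z^6$, let $K(\Xi)$ be the least constant such that
\[
\Bigl\|\sum_{\xi\in\Xi}a_\xi\,\e(\xi\cdot x)\Bigr\|_{L^4(\R^6/\Z^6)}
\le K(\Xi)\Bigl(\sum_{\xi\in\Xi}|a_\xi|^2\Bigr)^{1/2}
\]
for all complex $a_\xi$. It is monotone and subadditive in $\Xi$, and
$K(\Xi)\le(\#\Xi)^{1/2}$.

\begin{cor}
Let $L=(L',L''):\R^6\to\R^2\times\R$ be a linear map with
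$L(\Xi)\subset\mathcal N(\mu)$. Then
$K(\Xi)\le C_\varepsilon\mu^{-\varepsilon}\max K(\Xi')$, where $\Xi'$ runs over
the subsets of $\Xi$ for which $L'(\Xi')$ has diameter at most $\mu^{1/2}$. The
constant $C_\varepsilon$ depends only on $\varepsilon$.
\end{cor}

\begin{proof}
Take a grid whose lines avoid $L'(\Xi)$. Let
$f(x)=\sum a_\xi\e(\xi\cdot x)$, and let $f_\sigma$ be the subsum with
$L'\xi\in\sigma$. Choose a Schwartz function $\phi$ on $\R^3$ with
$\|\phi\|_4=1$ and with Fourier support in a sufficiently small ball about $0$.
For each $x$ apply Theorem \ref{dec} to $z\mapsto\phi(z)f(x+\tp Lz)$, and take
the $L^4$-norm in $x$. Minkowski's inequality gives
$\|f\|_4\ll_\varepsilon\mu^{-\varepsilon}(\sum\|f_\sigma\|_4^2)^{1/2}$, from
which the claim is immediate.
\end{proof}

\section{Additive energy of ternary forms of fixed determinant}

Fix a positive integer $D$. For $Y,P\ge1$, let $\cS(D;Y,P)$ be the set of
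positive definite
\[
Q=\begin{pmatrix}M&y\\ \tp y&c\end{pmatrix}\in\Sym_3(\Z),\qquad
M\in\Sym_2(\Z),
\]
such that $\det Q=D$, $\tr Q\le Y$ and $\det M\ge Y^2/P$. Let $\cS^*(D;Y,P)$ be
the union of its images under the permutations of the three variables. We
regard both as subsets of $\Z^6$. For $Q\in\cS(D;Y,P)$ put $\Delta=\det M$ and
$x=x(Q)=M^{-1}y$. Then
\begin{equation}\label{square}
Q\Bigl[\binom vw\Bigr]=M[v+wx]+\frac D\Delta w^2,\qquad
\frac YP\,1_2\le M\le Y1_2,\qquad M[x]\le Y.
\end{equation}

\begin{lem}\label{block}
The number of $Q\in\cS(D;Y,P)$ with a given block $M$ is $O(PY^\varepsilon)$.
Hence $\#\cS^*(D;Y,P)\ll PY^{3+\varepsilon}$.
\end{lem}

\begin{proof}
The class of $y$ in the group $\Z^2/M\Z^2$, which has order $\Delta$, satisfies
$M^{-1}[y]\equiv-D/\Delta\bmod1$. If this class has order $k$, then
$kM^{-1}[y]\in\Z$, so that $\Delta\mid kD$. It therefore generates a subgroup
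whose index divides $D$. Fix one such class $y_0$. For any other we have
$Dy=uy_0$ with some $u\bmod\Delta$, and then $Du^2\equiv D^3\bmod\Delta$. This
leaves $O(Y^\varepsilon)$ values of $u$, each giving at most $D^2$ classes. The
class of $y$ determines $x$ modulo $\Z^2$, and $|x|^2\le P$ by \eqref{square}.
So each class contributes $O(P)$ vectors $y$, and $y$ determines $c$.
\end{proof}

\begin{thm}\label{energy}
We have $K(\cS^*(D;Y,P))\ll P^CY^\varepsilon$.
\end{thm}

\begin{proof}
We approximate the cone of singular matrices by parabolic cylinders at a
succession of scales, following Pramanik and Seeger \cite{PS} (cf.\
\cite[Section 8]{BD}). It suffices to treat $\cS(D;Y,P)$. Fix $\mu<1/100$,
depending only on $\varepsilon$, such that
$C_\varepsilon\le\mu^{-\varepsilon}$. We sort the blocks $M$ into cubes of side
$\mu Y/(2P)$. This divides our set into $O(P^3)$ parts, on each of which
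\[
(1-\mu)M_0\le M\le(1+\mu)M_0
\]
for some $M_0$. Fix one part and put $|v|_0=M_0[v]^{1/2}$. Let $K_\rho$ be the
maximum of $K(\Xi)$ over the subsets $\Xi$ of this part for which $x(\Xi)$ has
diameter at most $\rho$ with respect to $|\cdot|_0$. By \eqref{square}, the
whole part has diameter at most $3Y^{1/2}$. We claim that
\begin{equation}\label{step}
K_\rho\le\mu^{-2\varepsilon}K_{\mu^{1/3}\rho}\qquad
\text{if }\ \rho\ge\rho_1:=(DP/\mu)^{1/2}Y^{-1}.
\end{equation}

Let $\Xi$ be such a subset and fix $x_0\in x(\Xi)$. The maps
\[
L'(Q)=\rho^{-1}M_0^{-1/2}(y-Mx_0),\qquad
L''(Q)=\rho^{-2}Q\Bigl[\binom{-x_0}1\Bigr]
\]
are linear in $Q$. For $Q\in\Xi$ put $t=\rho^{-1}M_0^{1/2}(x-x_0)$ and
$M_1=M_0^{-1/2}MM_0^{-1/2}$. Then $|t|\le1$, the eigenvalues of $M_1$ lie in
$[1-\mu,1+\mu]$, and
\[
L'(Q)=M_1t,\qquad L''(Q)=M_1[t]+\frac D{\rho^2\Delta}.
\]
Here $\bigl|M_1[t]-|M_1t|^2\bigr|\le2\mu$ and $D/(\rho^2\Delta)\le\mu$, so the
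Corollary to Theorem \ref{dec} applies. On a subset where $L'$ varies by at
most $\mu^{1/2}$, the vector $t$ varies by at most
$\mu^{1/2}+2\mu\le\mu^{1/3}$. This gives \eqref{step}.

Starting from $\rho=3Y^{1/2}$, we arrive below $\rho_1$ after $k$ steps, where
$\mu^{-k/3}\le3Y^{3/2}$. The total loss is
$\mu^{-2\varepsilon k}\ll Y^{9\varepsilon}$, and it remains to bound
$K_{\rho_1}$. Let $Q,Q'$ belong to our part and satisfy $|x-x'|_0\le\rho_1$,
where primes refer to $Q'$. Since $\Delta'\asymp\Delta\le Y^2$, we obtain from
\eqref{square} that
\[
Q'\Bigl[\binom vw\Bigr]\le2M'[v+wx]+2w^2M'[x-x']+\frac D{\Delta'}w^2
\ll P\,Q\Bigl[\binom vw\Bigr].
\]
In a reduced basis for $Q$ the entries of $Q$ are $O(1)$, because $Q$ is
integral of determinant $D$. In that basis the entries of $Q'$ are integers of
size $O(P)$. Thus there are $O(P^6)$ such $Q'$ for each $Q$, and
$K_{\rho_1}\ll P^3$.
\end{proof}

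\section{Bilinear sums over ternary forms on the minor arcs}

Fix positive integers $D_1$ and $D_2$. In this section $P,R\ge1$ and
$1<Y_1<Y_2\le Y_1^2$. Let $\cA$ be the set of primitive elements of
$\cS(D_1;Y_1,P)$, let $\cB=\cS^*(D_2;Y_2,P)$, and put
\[
\Min=\Min(Y_1Y_2,R),\qquad Z=\frac{Y_1^2}{Y_2},\qquad
\Theta=\frac1Z+\frac1R+\frac{Z^{25}+R^{15}}{Y_1^2}.
\]

\begin{thm}\label{bilinear}
For any complex numbers $\alpha_S,\beta_Q$ of modulus at most $1$,
\[
\int_{\Min}\Bigl|\sum_{S\in\cA}\sum_{Q\in\cB}\alpha_S\beta_Q\,
\e(\theta\tr(SQ))\Bigr|^2d\theta\ll P^C(Y_1Y_2)^{5+\varepsilon}\,\Theta^{1/2}.
\]
\end{thm}

We first study pairs of elements of $\cA$. Identify $S\in\cA$ with the vector
\[
s=(s_1,\dots,s_6)=(S_{11},S_{12},S_{22},S_{13},S_{23},S_{33}).
\]
Then $|s|\le Y_1$ and $s_1\ge Y_1/P$. Distinct $s,s'\in\cA$ span a plane $\Pi$,
since the matrices have the same determinant. Let $H=H(s,s')$ be the covolume
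of the lattice $\Lambda=\Pi\cap\Z^6$, and let $g=[\Lambda:\Z s+\Z s']$. Then
\begin{equation}\label{gH}
H\ge1,\qquad gH=|s\wedge s'|\le Y_1^2,
\end{equation}
and $g$ divides every minor $s_is'_j-s_js'_i$.

\begin{lem}\label{pairs}
{\rm(1)} A linear subspace of $\R^6$ of dimension $k\ge1$ contains
$O(Y_1^{k-1})$ elements of $\cA$.

{\rm(2)} For $H_0\ge1$, the number of pairs $s\ne s'$ in $\cA$ with
$H(s,s')\le H_0$ is $O(P^CY_1^{4+\varepsilon}(1+H_0/Y_1)^2)$.
\end{lem}

\begin{proof}
(1) Some $k$ of the six coordinates parametrize the subspace. In these
coordinates $\det S-D_1$ is a nonzero polynomial of degree at most $3$, so it
has $O(Y_1^{k-1})$ integral zeros of size at most $Y_1$.

(2) Fix $s$. As $s$ is primitive, $s'\equiv\lambda s\bmod g$ for some
$\lambda$. Taking determinants, we find that $D_1\lambda^3\equiv D_1\bmod g$,
and hence that $g\mid D_1(s_i'^3-s_i^3)$ for all $i$. Let $i$ be the first
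index with $s'_i\ne s_i$. There are $O(Y_1)$ choices for $(i,s'_i)$. Each of
them determines $s'_1$ and leaves $O(Y_1^\varepsilon)$ choices for $g$ and
$\lambda\bmod g$. For $j=2,3$ we then have
\[
s'_j\equiv\lambda s_j\bmod g,\qquad
|s'_j-s_js'_1/s_1|\le gH/s_1\le gPH_0/Y_1,
\]
which leaves $O(1+PH_0/Y_1)$ values of $s'_j$. The upper left block of $S'$ is
now fixed. Lemma \ref{block} bounds the number of its completions, as well as
the number of $s$.
\end{proof}

\begin{prop}\label{resonance}
Let $v(s,s')$ be the measure of the set of $(\theta,\theta')\in\Min\times\Min$
with $\langle\theta s-\theta's'\rangle\le1/Y_2$. Then
\[
\sum_{s,s'\in\cA}v(s,s')\ll P^CY_1^{4+\varepsilon}Y_2^{-2}\,\Theta .
\]
\end{prop}

\begin{proof}
The condition means that
\begin{equation}\label{res}
\theta s-\theta's'=n+e,\qquad n\in\Z^6,\quad |e|\le1/Y_2 .
\end{equation}
If $s=s'$, then $|s\wedge n|\le Y_1/Y_2<1$. Hence $n\in\Z s$ and
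$\langle\theta-\theta'\rangle\le P/(Y_1Y_2)$. These terms contribute
$O(P^CY_1^{2+\varepsilon}/Y_2)$, which corresponds to the term $1/Z$ of
$\Theta$.

Let $s\ne s'$, and let $J\ge1$ be the number of classes $n\in\Z^6/\Lambda$ at
distance at most $1/Y_2$ from $\Pi$. The map
$(\theta,\theta')\mapsto\theta s-\theta's'$ carries Haar measure to the uniform
probability measure on the torus $\Pi/\Lambda$, which has area $H$. Each of the
$J$ classes confines the image to a disc of radius at most $1/Y_2$. Therefore
\begin{equation}\label{vbound}
v(s,s')\ll J/(HY_2^2).
\end{equation}
For $n\notin\Lambda$, the distance from $n$ to $\Pi$ is the covolume of
$\Lambda+\Z n$ divided by $H$, and so is at least $1/H$. Packing balls in the
orthogonal complement of $\Pi$, we get $J\ll(1+H/Y_2)^4\ll Z^4$.

Suppose that $J>1$. Then $H\ge Y_2$, and $s,s'$ lie in a sublattice of $\Z^6$
of rank $3$ and covolume at most $H/Y_2\le Z$. Such a lattice has $20$ integral
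Pl\"ucker coordinates, so there are $O(Z^{20})$ possibilities for its span. By
Lemma \ref{pairs} (1) and \eqref{vbound}, these pairs contribute
\[
\ll Z^{20}Y_1^4\cdot Z^4Y_2^{-3}=Z^{25}Y_1^2Y_2^{-2}.
\]

Suppose that $J=1$ and $v(s,s')>0$. Then $n\in\Lambda$ in \eqref{res}, so
$gn=as-a's'$ with integers $a,a'$. The exterior product of \eqref{res} with
$s'$ gives $|g\theta-a|\,H\le Y_1/Y_2$. With \eqref{gH} this shows that
$\theta\in\Maj(Y_1Y_2,Y_1^2/H)$. Since $\theta\in\Min$, we must have
$H<Y_1^2/R$. There are $O(R^{15})$ rational planes with $H\le R$, and by Lemma
\ref{pairs} (1) they contribute $O(R^{15}Y_1^2Y_2^{-2})$. We divide the
remaining range into intervals $H_0<H\le2H_0$ with $R\le H_0<Y_1^2/R$. By Lemma
\ref{pairs} (2) and \eqref{vbound}, each of them contributes
\[
\ll P^CY_1^{4+\varepsilon}Y_2^{-2}\Bigl(\frac1{H_0}+\frac{H_0}{Y_1^2}\Bigr)
\ll P^CY_1^{4+\varepsilon}Y_2^{-2}R^{-1}.
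\]
Adding the contributions, we obtain the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
Put $\widetilde Q=(Q_{11},2Q_{12},Q_{22},2Q_{13},2Q_{23},Q_{33})$, so that
$\tr(SQ)=s\cdot\widetilde Q$. For $l\in\Z^6$ let
\[
c(l)=\sum_{\widetilde Q-\widetilde Q'=l}\beta_Q\overline{\beta_{Q'}},\qquad
k(l)=\sum_{s\in\cA}\int_{\Min}\e(\theta\,s\cdot l)\,d\theta .
\]
By Cauchy's inequality in $S$, the integral in the theorem is at most
$\#\cA\sum_lc(l)k(l)$. The function $c$ is supported in $|l|\le3Y_2$.
Parseval's identity, Lemma \ref{block} and Theorem \ref{energy} give
\[
\sum_l|c(l)|^2\le K(\cB)^4(\#\cB)^2\ll P^CY_2^{6+\varepsilon}.
\]
Take a Schwartz function $w\ge0$ on $\R^6$ with $w(x)\ge1$ for $|x|\le3$, whose
Fourier transform is supported in the unit ball. By Poisson summation and
Proposition \ref{resonance},
\[
\sum_lw(l/Y_2)|k(l)|^2\ll Y_2^6\sum_{s,s'\in\cA}v(s,s')
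\ll P^C(Y_1Y_2)^{4+\varepsilon}\,\Theta .
\]
Since $\#\cA\ll PY_1^{3+\varepsilon}$, Cauchy's inequality in $l$ completes the
proof.
\end{proof}

\section{The asymptotic formula for the representation numbers}

Put $r_0(m)=3c_0\sing(m)m^2$.

\begin{thm}\label{main}
There is an absolute constant $\delta>0$ such that, for all positive definite
$A,B\in\Sym_3(\Z)$ and all $X\ge1$,
\[
\sum_{m\le X}|r(m)-r_0(m)|\ll_{A,B}X^{3-\delta}.
\]
\end{thm}

We may assume that $X$ is large. For a sequence $f$ we write
$\widehat f(\theta)=\sum_{1\le m\le X}f(m)\e(m\theta)$, and we put $E=r-r_0$.
We begin with the major arcs and the main term.

\begin{lem}\label{major}
Let $1\le L\le X$.

{\rm(1)} For $\theta\in\Maj(X,L)$ we have
$\widehat E(\theta)\ll L^{10}X^{3-\kappa}$.

{\rm(2)} We have $\int_{\Min(X,L)}|\widehat r_0|^2\ll X^5L^{-1/9}$.
\end{lem}

\begin{proof}
(1) By Theorem \ref{count}, the sum of $r(m)$ over $m\le x$ with
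$m\equiv b\bmod q$ is $c_0\omega(b,q)x^3+O(q^8x^{3-\kappa})$. In the same sum
for $r_0$, we truncate $\sing(m)=\sum b_{q'}(m)$ at $q'\le x^{3/10}$. By
Proposition \ref{conv} this costs $O(x^{29/10})$. If $q'\nmid q$, each
exponential in $b_{q'}(m)$ contributes $O(q'x^2)$, so these $q'$ give
$O(x^{29/10})$ in all. By \eqref{density}, the $q'\mid q$ give
$c_0\omega(b,q)x^3+O(x^{29/10})$. Hence
$\sum_{m\le x}E(m)\e(am/q)\ll q^9x^{3-\kappa}$, and (1) follows by partial
summation.

(2) Truncate $\sing(m)$ at $L_0=L^{1/6}$. By Parseval's identity the tail
contributes $O(X^5L_0^{-2/3})$. There remain at most $L_0^2$ sums, each of them
$O(X^2/\langle\theta-a/q\rangle)$ with $q\le L_0$. On $\Min(X,L)$ we have
$\langle\theta-a/q\rangle>L/(L_0X)$, so these contribute $O(X^5L_0^5/L)$.
\end{proof}

Let $\Gamma_X=\{U\in\Gamma\mid N(U)\le X\}$ and $T=X^{1/2}$. For $U\in\Gamma$
with columns $u_1,u_2,u_3$ put $n(U)=u_1\times u_2$. This is the third column
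of $\tp U^{-1}$, and so
\begin{equation}\label{normal}
n(U'U)=\tp{U'}^{-1}n(U).
\end{equation}
On $\Gamma_X$ we have $\|U\|\ll T$ and $|n(U)|\le c_1X$ for some
$c_1=c_1(A,B)$.

\begin{lem}\label{fibre}
For $0\ne n\in\Z^3$, the number of $U\in\Gamma_X$ with $n(U)=n$ is
$O(X^2/|n|^2)$.
\end{lem}

\begin{proof}
We may assume that such a $U$ exists. Then the lattice $\Z^3\cap n^\perp$ has
covolume $|n|$ and a basis of vectors of length $O(T)$. Hence its minimum is
$\gg|n|/T$. Moreover there are $O(X/|n|)$ choices for $u_3$, which lies in a
fixed translate of it. The lattice has $O(1+t^2/|n|)$ primitive vectors $u_1$
with $t\le|u_1|<2t$. Each of them determines $u_2$ modulo $\Z u_1$, leaving
$O(T/t)$ choices. Summing over dyadic $t$ with $|n|/T\ll t\ll T$, we find
$O(X/|n|)$ pairs $(u_1,u_2)$.
\end{proof}

The next proposition brings most of $\Gamma_X$ within reach of Theorem
\ref{bilinear}.

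\begin{prop}\label{minor}
Let $R=X^{\kappa/50}$ and $P=X^\eta$, where $\eta>0$ is a sufficiently small
absolute constant. There is a sequence $r_1$ with $0\le r_1\le r$ such that
\[
\sum_{m\le X}(r(m)-r_1(m))\ll\frac{X^3}P,\qquad
\int_{\Min(X,R^2)}|\widehat r_1|^2\ll\frac{X^5}P .
\]
\end{prop}

\begin{proof}
Put $T_1=X^{17/100}$ and $T_2=X^{33/100}$, so that $T=T_1T_2$. For a unit
vector $\nu\in\R^3$ and $t\ge1$, let $g_\nu(t)\in SL_3(\R)$ be the symmetric
matrix acting as $t^2$ on $\R\nu$ and as $t^{-1}$ on $\nu^\perp$. If
$|g_\nu(t)v|\le1$, then $|v|\le t$ and $|\nu\cdot v|\le t^{-2}$. It follows
that
\begin{equation}\label{near}
\|g_{\nu'}(t)g_\nu(t)^{-1}\|\ll1\qquad\text{if }\ |\nu-\nu'|\le2t^{-3}.
\end{equation}

\emph{Definition of $r_1$.}
Let $\{\nu_j\}$ be a maximal $T_1^{-3}$-separated subset of the unit sphere.
Take a smooth partition of unity $\{\phi_j\}$ on the sphere, where
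$\phi_j\ge0$ is supported within $2T_1^{-3}$ of $\nu_j$ and has $k$-th
derivatives $O_k(T_1^{3k})$. Extend $\phi_j$ to $\R^3\smallsetminus\{0\}$ by
homogeneity of degree $0$. Put $g_j=g_{\nu_j}(T_1)$, and call $j$ good if
$|g_jv|\ge1/P$ for all $0\ne v\in\Z^3$.

We also choose two smooth functions with values in $[0,1]$. The function
$\psi$ on $\R^3$ equals $1$ for $2X/P\le|n|\le c_1X$, is supported in
$X/P\le|n|\le2c_1X$, and has $k$-th derivatives $O_k((P/X)^k)$. The function
$W$ on $\R$ equals $1$ on $[0,1-1/P]$, is supported in $[-1,1]$, and has $k$-th
derivative $O_k(P^k)$. We set
\[
r_1(m)=W(m/X)\sum_{N(U)=m}\ \sum_{j\text{ good}}(\psi\phi_j)(n(U)).
\]

\emph{The discarded matrices.}
The factor $W$ removes $O(X^3/P)$ by Theorem \ref{count}, and so does $\psi$ by
Lemma \ref{fibre}. If $j$ is not good, then by \eqref{near} every unit vector
$\nu$ within $T_1^{-3}/2$ of $\nu_j$ satisfies $|\nu\cdot v|\ll1/(PT_1^2)$ for
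some $0\ne v\in\Z^3$ with $|v|\ll T_1/P$. The set of all such $\nu$ has area
\[
\ll\sum_{0<|v|\ll T_1/P}\frac1{PT_1^2|v|}\ll P^{-3}.
\]
Hence only $O(T_1^6P^{-3})$ indices are not good. For $t\ge X/P\ge T_1^3$, the
support of $\phi_j$ contains $O(t^3T_1^{-6})$ integral vectors of length at
most $2t$. By Lemma \ref{fibre}, the sum of $(\psi\phi_j)(n(U))$ over
$\Gamma_X$ is therefore $O(X^3T_1^{-6})$ for each $j$. The first estimate of
the proposition follows.

\emph{The left factors.}
Let $j$ be good. The lattice $g_j\Z^3$ has covolume $1$ and minimum at least
$1/P$. Taking a reduced basis, we obtain $U_j\in\Gamma$ such that $h_j=g_jU_j$
satisfies $\|h_j\|\ll P^2$ and $\|h_j^{-1}\|\ll P^4$. Moving a scalar factor
from $A$ to $B$ does not change $N$, so we may assume that $A$ is primitive.
Then $S_j=A[U_j]$ is primitive, and
\[
\tr S_j\ll T_1^2P^4,\qquad
\tr S_j^{-1}\asymp\|h_j^{-1}g_j\|^2\gg T_1^4P^{-4}.
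\]
After a cyclic permutation of the columns of $U_j$, the leading principal minor
of $S_j$ of degree $2$ is the largest of the three. Thus
$S_j\in\cS(\det A;Y_1,P^C)$ with $Y_1=T_1^2P^C$.

Any given matrix occurs $O(P^{12})$ times among the $S_j$. Indeed, $S_j$
determines $U_j$ up to $O(1)$ possibilities. If $U_i=U_j$, then
$\|g_ig_j^{-1}\|=\|h_ih_j^{-1}\|\ll P^6$. Hence
$|\nu_i\cdot v|\ll P^6T_1^{-3}$ for all unit vectors $v\perp\nu_j$, and $\nu_i$
lies within $O(P^6T_1^{-3})$ of $\pm\nu_j$.

\emph{The right factors.}
Put $f_j(z)=(\psi\phi_j)(T_2^2g_jz)$. For $z=z_0\nu_j+z'$ with $z'\perp\nu_j$
we have
\[
T_2^2g_jz=Xz_0\,(\nu_j+T_1^{-3}z'/z_0).
\]
So $f_j$ is supported where $1/P\ll z_0\ll1$ and $|z'|\ll z_0$, and its $k$-th
derivatives are $O_k(P^k)$. Consequently $\Phi_j(z)=f_j(\tp h_j^{-1}z)$ is
supported in $P^{-C}\le|z|\le P^C$, and its Fourier transform satisfies
\begin{equation}\label{fourier}
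\mathcal F\Phi_j(\xi)\ll P^C(1+|\xi|)^{-4}
\end{equation}
uniformly in $j$. Write $U=U_jV$. By \eqref{normal} we have
$(\psi\phi_j)(n(U))=\Phi_j(n(V)/T_2^2)$.

Suppose that this number is nonzero and that $U\in\Gamma_X$. Then
$\|V^{-1}\|\ge|n(V)|\ge T_2^2P^{-C}$. The vector $\nu=n(U)/|n(U)|$ is
orthogonal to $u_1$ and $u_2$, and $\nu\cdot u_3=1/|n(U)|\le P/T^2$. Thus
$\|g_\nu(T)U\|\ll P$. From \eqref{near} and
\[
V=h_j^{-1}\cdot g_jg_\nu(T_1)^{-1}\cdot g_\nu(T_2)^{-1}\cdot g_\nu(T)U
\]
we get $\|V\|\le T_2P^C$. Let $\mathcal V$ be the set of all $V\in\Gamma$ that
satisfy these bounds for $\|V\|$ and $\|V^{-1}\|$. It does not depend on $j$.
For $V\in\mathcal V$, the matrix $Q_V=VB\,\tp V$ belongs to
$\cS^*(\det B;Y_2,P^C)$ with $Y_2=T_2^2P^C$, and it determines $V$ up to $O(1)$
possibilities.

\emph{The minor arcs.}
Since $N(U_jV)=\tr(S_jQ_V)$, Fourier inversion gives
\[
\widehat r_1(\theta)=\int_\R\int_{\R^3}\mathcal FW(t)\,
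F_\xi(\theta+t/X)\,d\xi\,dt,
\]
where
\[
F_\xi(\theta)=\sum_{j\text{ good}}\ \sum_{V\in\mathcal V}
\mathcal F\Phi_j(\xi)\,\e(\xi\cdot n(V)/T_2^2)\,\e(\theta\tr(S_jQ_V)).
\]
We have $\mathcal FW(t)\ll_k(1+|t|/P)^{-k}$ for every $k$, and we may assume
that $P\le R^{1/2}$. So the range $|t|>R/2$ contributes $O(1)$. If
$|t|\le R/2$ and $\theta\in\Min(X,R^2)$, then
\[
\theta+t/X\in\Min(X,R)\subset\Min(Y_1Y_2,R).
\]
By \eqref{fourier} and the two multiplicity bounds, $F_\xi$ is
$O(P^C(1+|\xi|)^{-4})$ times a sum of the kind considered in Theorem
\ref{bilinear}. Up to bounded powers of $P$ we have
\[
Y_1=X^{17/50},\quad Y_2=X^{33/50},\quad Z=X^{1/50},\quad
Z^{25}/Y_1^2=X^{-9/50},
\]
while $R\le X^{1/500}$. For small $\eta$, the hypotheses of Section 5 are
therefore satisfied and $\Theta\ll1/R$. By Minkowski's inequality,
\[
\int_{\Min(X,R^2)}|\widehat r_1|^2\ll P^CX^{5+\varepsilon}R^{-1/2}.
\]
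This is $O(X^5/P)$ when $\eta$ and $\varepsilon$ are small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Keep the notation of Proposition \ref{minor}, with $\eta$ so small that
$P\le R^{2/9}$. Put $\Maj=\Maj(X,R^2)$ and $r_2=r-r_1$. The set $\Maj$ has
measure $O(R^4/X)$, and both $\Maj$ and $\Maj-\Maj$ are contained in
$\Maj(X,2R^4)$. On the latter set Lemma \ref{major} (1) gives
\begin{equation}\label{Ebound}
\widehat E(\theta)\ll R^{40}X^{3-\kappa}=X^3R^{-10}.
\end{equation}

We first bound $I=\int_\Maj|\widehat r_2|^2$. Let
$u(m)=\int_\Maj\overline{\widehat r_2(\theta)}\,\e(m\theta)\,d\theta$. Then
\[
I=\sum_{m\in\Z}|u(m)|^2=\sum_{m\le X}r_2(m)u(m).
\]
Since $0\le r_2\le r$, Cauchy's inequality yields
\[
I^2\ll\frac{X^3}P\sum_{m\le X}\bigl(r_0(m)+E(m)\bigr)|u(m)|^2 .
\]
The part of the last sum involving $r_0$ is $O(X^2I)$ by Proposition
\ref{conv}. By \eqref{Ebound}, the part involving $E$ is
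\[
\int_\Maj\int_\Maj\overline{\widehat r_2(\theta)}\,\widehat r_2(\theta')\,
\widehat E(\theta-\theta')\,d\theta\,d\theta'
\ll X^3R^{-10}\cdot\frac{R^4}X\cdot I\ll X^2I .
\]
Hence $I\ll X^5/P$.

On $\Maj$ we write $\widehat r_1-\widehat r_0=\widehat E-\widehat r_2$, and we
use \eqref{Ebound} and the bound for $I$. On its complement we use Proposition
\ref{minor} and Lemma \ref{major} (2). Parseval's identity then gives
\[
\sum_{m\le X}|r_1(m)-r_0(m)|^2\ll X^5/P .
\]
Therefore $\sum_{m\le X}|E(m)|\ll X^3P^{-1}+X^3P^{-1/2}$, and we may take
$\delta=\eta/2$.
\end{proof}

\section{Applications}

As Theorem \ref{main} saves a power of $X$, we can restrict $m$ to the primes.
Let $\pi_{A,B}(X)$ be the number of $U\in\Gamma$ for which $N(U)$ is a prime
not exceeding $X$, and put
\[
\mathfrak c(A,B)=\prod_p\frac{1-\omega(0,p)}{1-1/p}.
\]

\begin{thm}\label{pnt}
For all positive definite $A,B\in\Sym_3(\Z)$ and every $k>0$,
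\[
\pi_{A,B}(X)=\frac{6\pi^2\,\mathfrak c(A,B)}{\zeta(3)\det A\det B}
\int_2^X\frac{t^2\,dt}{\log t}+O_{A,B,k}\Bigl(\frac{X^3}{(\log X)^k}\Bigr).
\]
The product $\mathfrak c(A,B)$ converges absolutely, and it is positive unless
some prime divides $N(U)$ for all $U\in\Gamma$.
\end{thm}

\begin{proof}
By Theorem \ref{main} and Proposition \ref{conv},
\[
\pi_{A,B}(X)=3c_0\sum_{q\le(\log X)^{3k}}\ \sum_{p\le X}b_q(p)\,p^2
+O\bigl(X^3(\log X)^{-k}\bigr).
\]
The Siegel--Walfisz theorem allows us to replace $b_q(p)$ by the mean of $b_q$
over the reduced residue classes modulo $q$. This mean is
$\mu(q)b_q(0)/\varphi(q)$, where $\mu$ and $\varphi$ are the functions of
M\"obius and Euler. We complete the sum over $q$ by Proposition \ref{conv}.
Since $b_p(0)=p\,\omega(0,p)-1$, it becomes the absolutely convergent product
\[
\prod_p\Bigl(1-\frac{b_p(0)}{p-1}\Bigr)=\mathfrak c(A,B).
\]
A factor vanishes only if $\omega(0,p)=1$.
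\end{proof}

Finally we specialize to $N(U)=\|U\|^2$.

\begin{thm}\label{standard}
Let $A=B=1_3$.

{\rm(1)} The number $\pi_{A,B}(X)$ is asymptotic to \eqref{explicit}.

{\rm(2)} We have $\sing(m)\asymp1$. For all but $O(X^{1-\delta/2})$ positive
integers $m\le X$,
\[
\#\{U\in SL_3(\Z)\mid\|U\|^2=m\}
=\frac{6\pi^2}{\zeta(3)}\,\sing(m)\,m^2\,\bigl(1+O(m^{-\delta/2})\bigr).
\]
\end{thm}

\begin{proof}
(1) Modulo $2$, the number $\|U\|^2$ is the sum of the coordinates of
$U\,\tp{(1,1,1)}$. This vector is uniformly distributed over the seven nonzero
vectors modulo $2$, and four of them have odd sum. So the factor of
$\mathfrak c(A,B)$ at $2$ is $8/7$.

Let $p$ be odd. In \eqref{bp} put $t=t_1t_3=1/t_2$ and $w=t_1+t_3$. Each pair
$(t,w)$ with $t\ne0$ occurs $1+\chi(w^2-4t)$ times, and $\sum_w\chi(1+tw)=0$.
Hence
\[
(p^3-1)\,b_p(0)=\sum_w\sum_{t\ne0}\chi\bigl((w^2-4t)(1+tw)\bigr).
\]
The inner sum vanishes for $w=0$. For $w\ne0$, the quadratic polynomial in $t$
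has a double root exactly when $w^3=-4$, and in that case $\chi(-w)=1$. The
inner sum is thus $-1-\chi(-w)$, increased by $p$ when $w^3=-4$. The
substitution $w=-2/x$ shows that the last equation has $\rho(p)$ solutions.
Therefore $(p^3-1)b_p(0)=1+p(\rho(p)-1)$, and Theorem \ref{pnt} gives
\eqref{explicit}.

(2) For odd $p$, Proposition \ref{local} gives
\[
\sum_{k\ge1}|b_{p^k}(m)|\le\frac{2p^{3/2}+p}{p^3-1}<1.
\]
So the product of the odd local factors of $\sing(m)$ is bounded away from $0$.
For $p=2$, consider the elements of $\Gamma$ whose columns are
\[
(1,0,0),\ (1,1,0),\ (y,z,1)\qquad\text{or}\qquad
(1,1,0),\ (1,1,1),\ (y+1,y,z).
\]
In the first family $u_1\cdot u_2$ is odd and $N$ takes the values
$4,5,6,8,9$. In the second $u_1\cdot u_3$ is odd and $N$ takes the values
$7,10,11$. Hence for every $m$ there is $j\in\{2,3\}$ such that
\[
\Omega=\{U\in SL_3(\Z_2)\mid N(U)\equiv m\bmod8,\ u_1\cdot u_j\text{ is odd}\}
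\]
is nonempty. Being defined modulo $8$, it has measure $\gg1$. For $t\in\Z_2$,
the substitution $u_j\mapsto u_j+4tu_1$ preserves $\Omega$ and adds
$8(t\,u_1\cdot u_j+2t^2\,u_1\cdot u_1)$ to $N(U)$. As a function of $t$, the
expression in parentheses is an isometry of $\Z_2$. So $N$ is uniformly
distributed in $m+8\Z_2$ on $\Omega$, and $2^k\omega(m,2^k)\gg1$ for $k\ge3$.
Together with Proposition \ref{conv}, this shows that $\sing(m)\asymp1$.

By Theorem \ref{main}, the inequality $|r(m)-r_0(m)|>m^{2-\delta/2}$ holds for
only $O(X^{1-\delta/2})$ integers $m$ in $(X/2,X]$. Summation over dyadic
intervals finishes the proof.
\end{proof}

\begin{rem}
(1) The integral matrices of degree $3$ and determinant $k\ne0$ form finitely
many cosets $\Gamma U_0$. Apply Theorem \ref{pnt} to each coset, with $A=1_3$
and $B=U_0\,\tp U_0$. It follows that the number of such matrices whose squared
norm is a prime not exceeding $X$ is asymptotic to a constant multiple of
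$X^3/\log X$. The constant is positive, because the coset of
$\mathrm{diag}(1,1,k)$ contains matrices of squared norms $k^2+2$ and $k^2+3$.

(2) We have not tried to optimize $\delta$. Our argument does not give the
asymptotic formula for every large $m$, and it does not apply to $SL_2(\Z)$,
where the representation numbers are bounded on average.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BL} V. Blomer and C. Lutsko, \emph{Hyperbolic lattice point counting
in unbounded rank}, J. Reine Angew. Math. 812 (2024); arXiv:2309.00522.

\bibitem{Bo} J. Bourgain, \emph{More on the sum-product phenomenon in prime
fields and its applications}, Int. J. Number Theory 1 (2005), 1--32.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$
decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve,
expanders, and sum-product}, Invent. Math. 179 (2010), 559--644.

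\bibitem{BK} J. Bourgain and A. Kontorovich, \emph{On representations of
integers in thin subgroups of $SL_2(\Z)$}, Geom. Funct. Anal. 20 (2010),
1144--1174.

\bibitem{BLS} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle
for random Fano hypersurfaces}, Ann. of Math. 197 (2023), 1115--1203.

\bibitem{BrD} J. Br\"udern and R. Dietmann, \emph{Random Diophantine equations,
I}, Adv. Math. 256 (2014), 18--45.

\bibitem{CDK} D. Chatzakos, P. Dimakis and C. Katsivelos, \emph{Pointwise
improvement of the error term in the higher rank hyperbolic lattice counting
problem}, arXiv:2610.16668.

\bibitem{DRS} W. Duke, Z. Rudnick and P. Sarnak, \emph{Density of integer
points on affine homogeneous varieties}, Duke Math. J. 71 (1993), 143--179.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Hyperbolic prime number
theorem}, Acta Math. 202 (2009), 1--19.

\bibitem{HN} T. Horesh and A. Nevo, \emph{Prime points in orbits: some
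instances of the Bourgain--Gamburd--Sarnak conjecture}, arXiv:1707.04746.

\bibitem{Ka} H. Katsurada, \emph{Explicit formulas for the twisted
Koecher--Maa{\ss} series of the Duke--Imamoglu--Ikeda lift and their
applications}, Math. Z. 276 (2014), 1049--1075.

\bibitem{KW} G. Kotsovolis and K. Woo, \emph{Prime number theorems for
polynomials from homogeneous dynamics}, arXiv:2312.11445.

\bibitem{NS} A. Nevo and P. Sarnak, \emph{Prime and almost prime integral
points on principal homogeneous spaces}, Acta Math. 205 (2010), 361--402;
numbering as in arXiv:0902.0692.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over
curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007),
61--103.

\bibitem{Se} A. Sedunova, \emph{On the hyperbolic prime number theorem},
arXiv:2609.28200.

\end{thebibliography}

\end{document}
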